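\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\def\C{{\mathbb C}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\one{{\mathbf 1}}
\def\fa{{\mathfrak a}}
\def\fg{{\mathfrak g}}
\def\fk{{\mathfrak k}}
\def\fh{{\mathfrak h}}
\def\fm{{\mathfrak m}}
\def\fs{{\mathfrak s}}
\def\noi{\noindent}
\def\v8{\vskip 8pt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\def\Vect{\mathrm{Vec}}
\def\new{\mathrm{new}}
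\def\old{\mathrm{old}}

\begin{document}

\title[Monodromy of Verlinde Spaces]{Unitary Modular Categories and the Monodromy of Verlinde Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A unitary modular category $\cC$ defines a representation of the mapping class group of each closed surface. For every $\cC$ and all large genera, we determine the semisimple part of the Lie algebra of its Zariski closure: it is cut out by the Lagrangian algebras in a bounded number of copies of $\cC\boxtimes\bar\cC$. Its simple factors are classical, have exponentially large rank, and act through tensor representations of bounded degree. For simple non-pointed categories we compute the connected monodromy group on the part which does not come from a smaller category. This gives all irreducible constituents of unitary quantum representations whose monodromy is a full classical group. As an application, we characterize the categories whose mapping class group representations have dense image in large genus.
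\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and Motivation.}

The Verlinde formula computes the rank of a projectively flat bundle on the moduli space of curves. The resulting representation of the mapping class group can be constructed from Hitchin's connection or from a Topological Quantum Field Theory (TQFT); for $SU(n)$ the two constructions agree \cite{La,AU}. The second applies to any modular category \cite{Tu}. A basic problem is to find the monodromy group, that is, the closure of the image.

Several structures keep this group from being as large as possible. Andersen and Masbaum \cite{AM} lifted the action of the $2$-torsion points of the Jacobian to the rank $2$ Verlinde spaces and matched the lifts with the involutions of \cite{BHMV}. At even levels these involutions split the spaces into `bricks', which the mapping class group permutes. Andersen and Fjelstad \cite{AF} obtained invariant subspaces from algebras in the category; see also \cite{RR}. In the other direction, Roberts \cite{Ro} proved irreducibility for $SU(2)$ at roots of unity of prime order, and Larsen and Wang \cite{LW} proved density for $SO(3)$ at such roots. Freedman, Larsen and Wang \cite{FLW} found the closures of the Jones representations of braid groups. These arguments use the particular eigenvalues of the twists or of the braiding.

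This paper treats all unitary modular categories at once, in large genus. We show in theorem \ref{A} that the semisimple part of the monodromy is exactly what is allowed by the Lagrangian algebras, {\em i.e.}, by the topological boundary conditions of several copies of the theory. Theorem \ref{B} shows that only classical groups of exponential rank occur. In theorems \ref{C} and \ref{D} we compute the monodromy explicitly for simple categories, and we classify the constituents on which it is a full classical group. In particular (corollary \ref{E}), the image is dense in the projective unitary group if and only if none of five evident obstructions is present.

The method is to study a group through its invariant tensors, following Larsen and Katz \cite{Ka}. We use the theorem of Guralnick and Tiep \cite{GT} on eighth moments, which depends on the classification of finite simple groups. We also use the description of \'etale algebras in a product by Davydov, Nikshych and Ostrik \cite{DNO}. A preliminary step is that Lagrangian algebras span the invariants in large genus. This is expected from the physics of `TQFT gravity' \cite{DS,Ba}, and its prototypes are theorems of Nebe, Rains and Sloane \cite{NRS} on Weil representations and of Dunfield and Thurston \cite{DT} on finite covers. We include a proof. It uses invariant theory in the manner of Procesi, and an operator version of the pigeonhole argument of \cite{DT}.

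Section \ref{prel} fixes the notation and lists the results we quote. The theorems are stated in section \ref{smr} and illustrated in section \ref{ex}. The other sections contain the proofs; remark \ref{log} explains how they fit together.

\section{Basic definitions and notation.}\label{prel}

The letters $\cC,\cD,\cE$ denote unitary modular categories. We write $I$ for the set of simple objects, $d_X\geq 1$ and $\theta_X$ for the dimension and twist of $X\in I$, and $\dim\cC=\sum d_X^2$. The category $\bar\cC$ is $\cC$ with the reversed braiding. We call $\cC$ {\em pointed} if all its simple objects are invertible. We call it {\em simple} if $\cC\neq\Vect$ and its only fusion subcategories are $\Vect$ and $\cC$. The group $\Aut(\cC)$ of isomorphism classes of braided autoequivalences is finite \cite{ENO}.

\v8\noi{\bf The Verlinde spaces.} (See \cite{Tu,BK}.) The TQFT-vector space $V_g(\cC)$ of a closed surface of genus $g$ is the skein module of a handlebody. Thus
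\begin{equation}\label{V}
V_g(\cC)=\bigoplus_{X_1,\dots,X_g\in I}\Hom(X_1\otimes X_1^*\otimes\dots\otimes X_g\otimes X_g^*,\one).
\end{equation}
The vector $[f]$ is obtained by closing up a coupon $f$ with $g$ bands through the handles. This makes sense for non-simple $X_i$ as well. The empty graph is denoted by $v_0$.

The usual central extension $\Gamma_g$ of the mapping class group acts linearly and unitarily on $V_g(\cC)$. It has finite abelianization if $g\geq3$. One has $V_g(\cC\boxtimes\cD)=V_g(\cC)\otimes V_g(\cD)$ and $V_g(\bar\cC)\cong V_g(\cC)^*$.

Let $V_g(X_1,\dots,X_m)$ be the space of a surface with colored boundary. For $g\geq1$, the Verlinde formula gives
\begin{gather}
\dim V_g\geq(\dim\cC)^{g-1},\qquad \sum_{X\in I} d_X\dim V_g(X)=(\dim\cC)^g,\label{ver1}\\
\dim V_g(X_1,\dots,X_m)\leq |I|\,(\dim\cC)^{g-1}\,d_{X_1}\cdots d_{X_m}.\label{ver2}
\end{gather}

\begin{definition}
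The {\em monodromy group} $G_g(\cC)$ is the Zariski closure of the image of $\Gamma_g$ in $GL(V_g(\cC))$. It is reductive. The derived algebra of its Lie algebra is the {\em monodromy algebra} $\fm_g(\cC)$.
\end{definition}

\noi{\bf \'Etale algebras.} (See \cite{KO,DMNO}, and \cite{GYZ} for unitarity.) By an {\em \'etale algebra} we mean a commutative separable algebra $A$ in $\cC$ with $\Hom(\one,A)=\C$. Given the other two conditions, separability holds if and only if $\theta_A=1$ and the pairing $A\otimes A\to A\to\one$ is non-degenerate.

The local $A$-modules form a unitary modular category, denoted here by $\cC_A$, of dimension $\dim\cC/d_A^2$. The \'etale algebras in $\cC_A$ are the \'etale algebras in $\cC$ containing $A$. One calls $A$ {\em Lagrangian} if $\cC_A=\Vect$. There are finitely many \'etale algebras in $\cC$ up to isomorphism (this is also visible in the proof of proposition \ref{span}).

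We use theorem 3.6 of \cite{DNO} in the following form.

\begin{proposition}[Davydov, Nikshych and Ostrik]\label{dno}
The \'etale algebras $A$ in $\cC\boxtimes\cD$ are classified by the following data: the \'etale algebras $A_1=A\cap\cC$ and $A_2=A\cap\cD$, fusion subcategories $\cB_1\subset\cC_{A_1}$ and $\cB_2\subset\cD_{A_2}$, and a braided equivalence $\phi\colon\cB_1\to\bar\cB_2$. In $\cC_{A_1}\boxtimes\cD_{A_2}$, the algebra $A$ is the canonical algebra
$$L_\phi=\bigoplus_{X\in I(\cB_1)} X^*\boxtimes\phi(X).$$
\end{proposition}

If $A_1=A_2=\one$, then $A$ determines $\phi$ up to isomorphism, and $A$ is Lagrangian if and only if $\cB_1=\cC$ and $\cB_2=\cD$.

\v8\noi{\bf The forms $\omega_A$.} Let $F\colon\cC\to\cD$ be a linear functor with a braided lax monoidal structure $\mu$. Assume that $F(\one)=\one$, that $F$ preserves twists, and that the induced pairing $F(X^*)\otimes F(X)\to\one$ identifies $F(X^*)$ with $F(X)^*$. We then put
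$$V_g(F)\colon V_g(\cC)\to V_g(\cD),\qquad [f]\mapsto[F(f)\circ\mu].$$
This map sends $v_0$ to $v_0$. It is compatible with composition, with $\boxtimes$, and with boundary connected sum. If $F$ is a braided equivalence, it is the natural $\Gamma_g$-isomorphism; so $\Aut(\cC)$ acts on $V_g(\cC)$ and commutes with $\Gamma_g$.

An \'etale algebra $A$ gives two such functors. The first, $F_A\colon\cC\to\cC_A$, sends $X$ to the largest local submodule of $A\otimes X$. The second, $\Omega_A\colon\cC\to\Vect$, sends $X$ to $\Hom(\one,A\otimes X)$.

\begin{definition}
We denote by $\omega_A$ the linear form $V_g(\Omega_A)$ on $V_g(\cC)$.
\end{definition}

If $A\subset L$, then $\Omega_L$ is the composite of $F_A$ with the functor $\Omega_L$ of $\cC_A$. Hence
\begin{equation}\label{fact}
\omega_L\ \text{ factors through }\ V_g(F_A).
\end{equation}

Up to a non-zero scalar, $\omega_L$ is the genus $g$ correlator of the commutative Frobenius algebra $L$. It is known that {\em $\omega_L$ is $\Gamma_g$-invariant if $L$ is Lagrangian}. Indeed, $L$ is then modular invariant \cite[theorem 3.4]{KR}, and modular Frobenius algebras have invariant correlators in every genus \cite{FS}.

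For $L=L_{\rm id}$ in $\cC\boxtimes\bar\cC$ one has $\Omega_L(X\boxtimes Y)=\Hom(\one,X\otimes Y)$. So $\omega_L$ pairs each summand of (\ref{V}) perfectly with the summand having the dual colors. We write $\langle\ ,\ \rangle$ for this invariant duality between $V_g(\cC)$ and $V_g(\bar\cC)$. For a braided equivalence $\phi\colon\cC\to\bar\cD$, it follows that
\begin{equation}\label{graph}
\omega_{L_\phi}(x\otimes y)=\langle V_g(\phi)x,y\rangle.
\end{equation}

\begin{definition}
An irreducible constituent of $V_g(\cD)$ is {\em old} if it is isomorphic to a constituent of $V_g(\cD_A)$ for some \'etale algebra $A\neq\one$, and {\em new} otherwise. We write $V_g(\cD)=V_g^\old(\cD)\oplus V_g^\new(\cD)$ accordingly.
\end{definition}

By induction, every constituent of $V_g(\cC)$ is isomorphic to a new constituent of some $V_g(\cC_A)$.

\section{Statement of the main results.}\label{smr}

Throughout, `for large $g$' means for all $g$ beyond a bound depending on the category.

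A Lagrangian algebra $L$ in $(\cC\boxtimes\bar\cC)^{\boxtimes n}$ gives an invariant $n$-linear form $\omega_L$ on $\End V_g(\cC)$. The first theorem says that these are the only constraints on the monodromy algebra.

\begin{theorem}\label{A}
There is an absolute constant $n_0$ with the following property. Let $\cC$ be a unitary modular category, and let $\fh\subset\mathfrak{gl}(V_g(\cC))$ be the annihilator of the forms $\omega_L$ for all Lagrangian algebras $L$ in $(\cC\boxtimes\bar\cC)^{\boxtimes n}$, $n\leq n_0$. Then, for large $g$,
$$\fm_g(\cC)=[\fh,\fh].$$
\end{theorem}

\begin{theorem}\label{B}
For every unitary modular category $\cC$ there are constants $c>1$ and $b$ such that the following holds for large $g$.

(i) Every simple ideal of $\fm_g(\cC)$ is isomorphic to $\mathfrak{sl}(W)$, $\mathfrak{so}(W)$ or $\mathfrak{sp}(W)$, with $\dim W\geq c^g$.

(ii) Every irreducible $\fm_g(\cC)$-submodule of $V_g(\cC)$ occurs in a tensor product of at most $b$ of these modules $W$ and their duals.
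\end{theorem}

To be more explicit, put $Q=\Aut(\cD)$ and write
$$V_g^\new(\cD)=\bigoplus_\chi\ \chi\otimes N_\chi,$$
where $\chi$ runs through the irreducible representations of $Q$. We will see in proposition \ref{newp} that for large $g$ the $N_\chi$ are the new constituents. They are pairwise non-isomorphic, and
\begin{equation}\label{dimN}
\dim N_\chi\sim\frac{\dim\chi}{|Q|}\,\dim V_g(\cD)\qquad(g\to\infty).
\end{equation}
If $\cD\simeq\bar\cD$, duality permutes the $N_\chi$.

\begin{theorem}\label{C}
Let $\cD$ be simple and not pointed. For large $g$, the identity component of the monodromy group on $V_g^\new(\cD)$ is as follows.

(i) If $\cD\not\simeq\bar\cD$, it is $\prod_\chi SL(N_\chi)$.

(ii) If $\cD\simeq\bar\cD$, it is a product with one factor $SL(N_\chi)$ for each pair of distinct dual constituents, and one factor $SO(N_\chi)$ or $Sp(N_\chi)$ for each self-dual constituent.
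\end{theorem}

There are no other constituents with full classical monodromy.

\begin{theorem}\label{D}
Let $\cC$ be a unitary modular category and let $g$ be large. Let $U$ be an irreducible constituent of $V_g(\cC)$ with $\dim U>1$, and choose $\cD=\cC_A$ for which $U$ is new. Then $\fm_g(\cC)$ acts on $U$ as $\mathfrak{sl}(U)$, $\mathfrak{so}(U)$ or $\mathfrak{sp}(U)$ if and only if $\cD$ is simple and not pointed.
\end{theorem}

\begin{corollary}\label{E}
For a unitary modular category $\cC\neq\Vect$, the following are equivalent.

(i) The mapping class group has dense image in $PU(V_g(\cC))$ for all large $g$.

(ii) It has dense image for infinitely many $g$.

(iii) The category $\cC$ is simple, is not pointed, has no \'etale algebra other than $\one$, has $\Aut(\cC)=1$, and is not braided equivalent to $\bar\cC$.
\end{corollary}

\begin{remarks}{\em
(i) The proofs do not give an effective bound on the genus.

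(ii) Theorems \ref{A} and \ref{B} concern the derived algebra. We do not prove that the connected monodromy group of an arbitrary $\cC$ has finite center. In theorem \ref{C} the whole connected group is determined.

(iii) The same results hold for the preimage of the Torelli group, because finite-dimensional unitary representations of $Sp(2g;\mathbb Z)$ have finite image for $g\geq2$.
}\end{remarks}

\begin{remark}\label{log}{\em
Section \ref{inv} finds the invariant forms. Section \ref{newsec} deduces that each new constituent occupies a definite fraction of its Verlinde space. Theorem \ref{A} follows from section \ref{inv} and a lemma on reductive groups, and theorem \ref{B} follows from section \ref{newsec}; both are proved in section \ref{gen}. The remaining statements are proved in section \ref{simp}.
}\end{remark}

\section{Relationship with the brick decomposition.}\label{ex}

Let $\cC$ be the $SU(2)$-category of level $k\geq3$, with colors $0,\dots,k$. The involutions of \cite{BHMV,AM} are the curve operators of the fusion subcategory with colors $\{0,k\}$. They span a small invariant subalgebra of $\End V_g(\cC)$. The proof of theorem \ref{D} shows that every proper non-trivial fusion subcategory constrains the monodromy in this way, on every new constituent.

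For odd $k$, the involutions act on a tensor factor, and the other factor is the $SO(3)$-theory given by the even colors. That category satisfies condition (iii) of corollary \ref{E}; the absence of \'etale algebras is in \cite{KO}. When $k+2$ is prime, the resulting density agrees with \cite{LW}.

The quantum group categories of types $G_2$, $F_4$ and $E_8$ have no such involutions. At every level $k\geq3$ they are simple \cite{Sa} and not pointed, so theorem \ref{C} applies.

Finally, tensor products are needed in theorem \ref{B}(ii). If $\cD$ satisfies condition (iii) of corollary \ref{E} and $W=V_g(\cD)$, then $\fm_g(\cD\boxtimes\cD)=\mathfrak{sl}(W)$, acting on $S^2W\oplus\Lambda^2W$.

\section{The invariant forms.}\label{inv}

\begin{proposition}\label{span}
For large $g$, the $\Gamma_g$-invariant linear forms on $V_g(\cE)$ are spanned by the $\omega_L$ with $L$ Lagrangian. Moreover, non-isomorphic algebras $L$ give different forms.
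\end{proposition}

We may assume that the kernel of the extension $\Gamma_g$ acts trivially, since otherwise there are no invariant forms and no Lagrangian algebras. Let $R_g$ be the space of coinvariants of $\Gamma_g$ on $V_g(\cE)$. A ribbon graph in any oriented handlebody of genus $g$ defines an element of $R_g$, which depends only on its diffeomorphism type. Boundary connected sum gives a commutative product $R_g\otimes R_h\to R_{g+h}$. Multiplying by the empty solid torus, we form the commutative algebra
$$R=\varinjlim R_g.$$
In $R$, one may attach an empty $1$-handle to a handlebody without changing its class.

\begin{lemma}\label{pig}
If $g\geq\dim\cE$, then $R_{g-1}\to R_g$ is onto. Hence $R_g=R$ for large $g$.
\end{lemma}

\begin{proof}
Fix $X_1,\dots,X_g\in I$ and put $Z=X_1\otimes\dots\otimes X_g$. For $0\leq i<j\leq g$, let $W^{ij}_Y\in\End Z$ be given by a circle of color $Y$ around the strands $i+1,\dots,j$. By modularity,
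$$P_{ij}=\frac1{\dim\cE}\sum_{Y\in I}d_YW_Y^{ij}$$
is the projection onto the $\one$-isotypic part of $X_{i+1}\otimes\dots\otimes X_j$.

Let $M_i\in\End(Y\otimes Z)$ be the double braiding of $Y$ with $X_1\otimes\dots\otimes X_i$, with $M_0=1$. It is unitary, and for $i<j$ the partial trace of $M_i^*M_j$ over $Y$ is $W_Y^{ij}$. Taking the partial trace of $(\sum M_i)^*(\sum M_j)$, we get
$$(g+1)d_Y+\sum_{i<j}(W_Y^{ij}+W_{Y^*}^{ij})\geq0.$$
For $Y=\one$ the left side is $(g+1)^2$. Multiply by $d_Y/\dim\cE$ and sum over $Y$:
$$(g+1)+2\sum_{i<j}P_{ij}\ \geq\ \frac{(g+1)^2}{\dim\cE}\ >\ g+1.$$
Thus $\sum P_{ij}$ is invertible.

After reordering the inputs of the coupons in (\ref{V}) by a braid, it follows that $V_g(\cE)$ is spanned by vectors $[f\circ P_{ij}]$. Consider the disk which separates the inputs $X_{i+1},\dots,X_j$ from the other inputs. It does not separate the handlebody, and $[f\circ P_{ij}]$ is a sum of graphs disjoint from it. So the class of this vector comes from $R_{g-1}$.

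The dimensions of the $R_g$ are therefore eventually non-increasing, and the maps are eventually bijective.
\end{proof}

Let $\sigma_i$ be the standard generators of the braid group. For $X\in I$, let $p_m$ be the orthogonal projection onto the largest subobject of $X^{\otimes m}$ on which all $\sigma_i$ act as $-1$.

\begin{lemma}\label{anti}
If $\theta_X=1$ and $m>d_X$, then $p_m=0$.
\end{lemma}

\begin{proof}
In $\End(X^{\otimes m+1})$, put $p=p_m\otimes1$ and $b_i=\sigma_m\cdots\sigma_i$, with $b_{m+1}=1$. For $i<j$ the braid relations give
$$b_ib_j^{-1}=(\sigma_{j-1}^{-1}\cdots\sigma_{m-1}^{-1})\,\sigma_m\,(\sigma_{m-1}\cdots\sigma_i).$$
The partial trace of $\sigma_m$ is $\theta_X=1$. Hence $\tr(pb_ib_j^{-1}p)=(-1)^{i+j+1}\tr p_m$. With $a=\sum_{i=1}^{m+1}(-1)^ib_i$, this gives
$$0\leq\tr(paa^*p)=(m+1)(d_X-m)\tr p_m.$$
So $\tr p_m=0$, and $p_m=0$.
\end{proof}

\noi{\bf Diagrams.} A {\em diagram} is an abstract directed graph with edges colored by $I$; circles are allowed. There are four kinds of vertices:
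\begin{itemize}
\item vertices with inputs $X,Y$ and output $Z$, labeled linearly by a morphism $X\otimes Y\to Z$;
\item a {\em unit}, with one output $\one$;
\item a {\em counit}, with one input $\one$;
\item {\em cups}, with outputs $X,X^*$.
\end{itemize}
Replace each vertex by a ball containing the corresponding coupon, and each edge by a $1$-handle containing a band. A closed connected diagram then gives an element of $R$. The framings of the bands do not matter, since they can be changed by twisting the handles. To a disconnected diagram we assign the product of the classes of its components.

Each vector in (\ref{V}) is a combination of {\em standard} diagrams, which consist of $g$ cups, followed by a tree, followed by a counit. So closed diagrams span $R$. The following local relations hold in $R$.

\begin{itemize}
\item[(a)] Trees with one output satisfy the linear relations which hold between the morphisms they represent. The inputs of a tree may be permuted, provided the morphism is composed with a corresponding braid.
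\item[(b)] The unit and the counit are mutually inverse.
\item[(c)] The cup is inverse, on both sides, to the evaluation vertex $X^*\otimes X\to\one$ followed by the counit.
\end{itemize}

Indeed, (a) and (c) come from skein relations in a ball and diffeomorphisms of that ball, and (b) holds because an empty $1$-handle may be cut.

Let $\fa_m(X)=\sum\sgn(\pi)\pi$ be the antisymmetrizer on $m$ edges of color $X$.

\begin{lemma}\label{CH}
Assume either that $\theta_X=1$ and $m>d_X$, or that $\theta_X\neq1$ and $m=1$. Then every closed diagram containing $\fa_m(X)$ is zero in $R$.
\end{lemma}

\begin{proof}
In the second case, twisting a handle multiplies the diagram by $\theta_X$.

In the first case, remove the antisymmetrizer, thicken the rest, and join the components by empty $1$-handles. This gives a handlebody with $m$ incoming and $m$ outgoing bands ending on its boundary. Move the outgoing ends into one disk, and insert $x\in\End(X^{\otimes m})$ in a collar of that disk. Then join outgoing to incoming ends by $m$ separate $1$-handles. We obtain a linear map $\Phi\colon\End(X^{\otimes m})\to R$.

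A braid in the collar can be undone by a diffeomorphism which permutes the ends. So if $b_\pi$ is a braid lifting $\pi$, then $\Phi(b_\pi)$ is the class of our diagram with $\pi$ inserted. For the same reason $\Phi(bx)=\Phi(x)$ for every pure braid $b$. It follows that $\Phi(x)=\Phi(ex)$, where $e$ projects onto the invariants of the pure braid group. But $e\sum\sgn(\pi)b_\pi=m!\,p_m$, which is zero by lemma \ref{anti}.
\end{proof}

\begin{proof}[Proof of proposition \ref{span}]
Let $t_X\in R$ be the circle of color $X$. Closing one edge of $\fa_j(X)$ gives $(t_X-j+1)\fa_{j-1}(X)$. By lemma \ref{CH}, we have $t_X(t_X-1)\cdots(t_X-m+1)=0$. Thus $R$ is a finite product of non-zero algebras $R(n)$ in which $t_X=n_X$ is a non-negative integer, with $n_X=0$ if $\theta_X\neq1$. Closing edges one at a time, we see that $\fa_{n_X+1}(X)$ vanishes in $R(n)$.

Assign the space $\C^{n_X}$ to each color $X$ and a tensor to each kind of vertex, linearly in its label. Let $Y_n$ be the affine scheme of such assignments satisfying (a), (b) and (c). The group $K=\prod GL(n_X)$ acts on it. By the two fundamental theorems of invariant theory \cite{Pr}, the $K$-invariant polynomials in the tensors are the combinations of closed diagrams, modulo the relations $t_X=n_X$ and $\fa_{n_X+1}(X)=0$. Since $K$ is reductive, the invariants in the ideal of $Y_n$ are obtained by closing up (a), (b) and (c) with further diagrams. Hence there is a surjective homomorphism
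$$\C[Y_n]^K\longrightarrow R(n).$$

By (a), a point of $Y_n$ is a braided lax monoidal structure on the functor $X\mapsto\C^{n_X}$. Equivalently, it is a commutative algebra structure on $A=\bigoplus(X^*)^{\oplus n_X}$, the functor being $\Omega_A$. Relations (b) and (c) say that $\Hom(\one,A)=\C$ and that the pairing is non-degenerate; they also determine the counit and the cups. Thus the points of $Y_n$ are \'etale algebras, and the $K$-orbits are their isomorphism classes.

A separable algebra has vanishing second Hochschild cohomology. So each first order deformation of its multiplication comes from an infinitesimal automorphism of the object $A$. The tangent space of $Y_n$ at each point is therefore the tangent space of the orbit, and $Y_n$ is a finite disjoint union of reduced orbits.

It follows that $R$ is a product of copies of $\C$, and that each of its characters is the evaluation of diagrams in some \'etale algebra $A$. On $V_g(\cE)$ this character is $\omega_A$. In genus one, the $S$-matrix gives the relation
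$$\sum_X d_Xt_X=\sqrt{\dim\cE}$$
in $R$. Hence $d_A^2=\dim\cE$, and $A$ is Lagrangian. With lemma \ref{pig}, this proves the first assertion.

For the second, use (c) to insert a cup and an evaluation into each edge leaving a trivalent vertex, and into each circle. A closed diagram becomes a union of trees ending in counits, whose leaves are units or are paired by cups. By (a) and (b) it is a combination of standard diagrams. Now suppose $\omega_L=\omega_{L'}$ in infinitely many genera, and hence in all. Then $L$ and $L'$ have the same $n_X$, and all $K$-invariant functions agree on them. Since the orbits are closed, $L\cong L'$.
\end{proof}

\section{The new constituents and their dimensions.}\label{newsec}

In this section we fix $\cD$, and put $V_g=V_g(\cD)$ and $Q=\Aut(\cD)$.

\begin{lemma}\label{kill}
Let $L$ be a Lagrangian algebra in $\cD\boxtimes\cE$ with $L\cap\cD\neq\one$. Then $\omega_L$ vanishes on $V_g^\new(\cD)\otimes V_g(\cE)$.
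\end{lemma}

\begin{proof}
We first check that $V_g(F_A)$ is equivariant for every \'etale algebra $A$ in $\cD$. The algebra $L_{\rm id}$ of $\cD_A\boxtimes\overline{\cD_A}$ is also a Lagrangian algebra in $\cD\boxtimes\overline{\cD_A}$. There its form is $\langle V_g(F_A)x,y\rangle$. This form is invariant, which proves the claim.

If $A\neq\one$, then $V_g(F_A)$ kills $V_g^\new(\cD)$ by Schur's lemma. Now apply (\ref{fact}) to the subalgebra $(L\cap\cD)\boxtimes\one$ of $L$.
\end{proof}

Next we estimate how operators supported on disjoint subsurfaces decompose $V_g$. Fix $h\geq1$ and a non-zero idempotent $e=(e_X)$ in $\prod_{X\in I}\End V_h(X)$. Put
$$\tau=(\dim\cD)^{-h}\sum_X d_X\operatorname{rank}e_X.$$
By (\ref{ver1}), $0<\tau\leq1$. Cut off $m=\lfloor(g-1)/h\rfloor$ handlebodies of genus $h$ along disjoint disks. By the gluing axiom, $e$ gives commuting idempotents $e_1,\dots,e_m$ on $V_g$. For $J\subset\{1,\dots,m\}$, let $V_J$ be the subspace on which $e_i=1$ for $i\in J$ and $e_i=0$ for $i\notin J$.

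\begin{lemma}\label{bin}
One has $\dim V_J\leq|I|\,\tau^{|J|}(1-\tau)^{m-|J|}\dim V_g$.
\end{lemma}

\begin{proof}
The remaining piece has genus $g-mh\geq1$. Sum over the colors of its $m$ boundary circles and apply (\ref{ver2}). By (\ref{ver1}), the $i$-th circle contributes $\tau(\dim\cD)^h$ if $i\in J$, and $(1-\tau)(\dim\cD)^h$ otherwise. Finally use $(\dim\cD)^{g-1}\leq\dim V_g$.
\end{proof}

Let $\gamma$ be a non-separating meridian in the remaining piece. For a $Q$-stable set $T\subset I$, let $V_g[T]$ be the summand on which the color of $\gamma$ lies in $T$.

\begin{lemma}\label{trace}
If $1\neq\phi\in Q$, then $\Tr(\phi\,|\,V_g[T])=o(\dim V_g)$.
\end{lemma}

\begin{proof}
By propositions \ref{dno} and \ref{span} and formula (\ref{graph}), $\phi$ acts non-trivially on some $V_h$. Let $P\subset V_h$ be the plane spanned by $v_0$ and an eigenvector with eigenvalue $\zeta\neq1$. Let $e_\one$ be a $\phi$-equivariant projection onto $P$, and put $e_X=0$ for $X\neq\one$.

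The action of $\phi$ respects boundary connected sums. So $V_J\cap V_g[T]$ is the tensor product of $P^{\otimes J}$ with another representation of the finite group generated by $\phi$. The trace of $\phi$ on it is therefore at most $\lambda^{|J|}\dim V_J$ in absolute value, where $\lambda=|1+\zeta|/2<1$. Summing over $J$ with lemma \ref{bin}, we obtain the bound $|I|(1-\tau+\lambda\tau)^m\dim V_g$.
\end{proof}

\begin{proposition}\label{newp}
For large $g$, the $N_\chi$ are irreducible and pairwise non-isomorphic. One has $\dim V_g^\old=o(\dim V_g)$, and formula (\ref{dimN}) holds.
\end{proposition}

\begin{proof}
Apply proposition \ref{span} to $\cD\boxtimes\bar\cD$. By lemma \ref{kill}, proposition \ref{dno} and (\ref{graph}), the commutant of $\Gamma_g$ on $V_g^\new$ is spanned by $Q$. So the non-zero $N_\chi$ are irreducible and pairwise non-isomorphic.

The commutant on all of $V_g$ has bounded dimension, so all multiplicities in $V_g$ are bounded. If $A\neq\one$, then $\dim V_g(\cD_A)=o(\dim V_g)$ by (\ref{ver1}) and (\ref{ver2}). This gives the estimate for $V_g^\old$. Formula (\ref{dimN}) now follows from lemma \ref{trace} with $T=I$. In particular all the $N_\chi$ are non-zero.
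\end{proof}

\section{The monodromy algebra of an arbitrary category.}\label{gen}

For a group $H\subset GL(W)$, the eighth moment $M_8(H)$ is the dimension of the space of $H$-invariants in $(\End W)^{\otimes4}$. We need the following case of \cite[theorem 1.4]{GT}.

\begin{proposition}[Guralnick and Tiep]\label{gt}
Let $\dim W\geq9$, and let $H$ be $SL(W)$, $SO(W)$ or $Sp(W)$. Every finite subgroup $F\subset H$ satisfies $M_8(F)>M_8(H)$.
\end{proposition}

\begin{lemma}\label{group}
There is an absolute constant $n_0$ with the following property. Let $G\subset H\subset GL(V)$ be reductive groups, not necessarily connected, with the same invariants in $(\End V)^{\otimes n}$ for all $n\leq n_0$. Then their Lie algebras satisfy $[\fh,\fh]\subset\fg$.
\end{lemma}

\begin{proof}
Write $n_0=2j_0$. For $j\leq j_0$, the two groups have the same commutant on $(\End V)^{\otimes j}$, hence the same submodules. In particular $\fg$ is an ideal of $\fh$.

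Suppose that a simple ideal $\fs$ of $\fh$ is not contained in $\fg$. Then $[\fg,\fs]=0$, so the stabilizer of $\fs$ in $G$ has finite image $F$ in $\Aut(\fs)$. Let $T\subset\fs^{\otimes j}$ be $F$-stable, with $1\leq j\leq j_0$. The $G$-conjugates of $\fs$ are independent subspaces. So the $G$-module generated by $T$ meets $\fs^{\otimes j}$ exactly in $T$. That module is $H$-stable, and therefore $T$ is $\fs$-stable.

Let $F_0$ be the intersection of $F$ with the adjoint group $\Int(\fs)$. The quotient $F/F_0$ embeds in $S_3$, and $F$ acts irreducibly on $\fs$, so $F_0\neq1$. The $F_0$-invariants in $\fs^{\otimes j}$ are $F$-stable. They thus form a representation of the simple group $\Int(\fs)$ with non-trivial kernel, that is, a trivial representation. We conclude that the finite group $F_0$ has the same invariants as $\Int(\fs)$ in $\fs^{\otimes j}$, for all $j\leq j_0$.

Suppose first that $\fs$ is classical, with natural module $W$ of dimension at least $9$. Every constituent of $\End W$ occurs in $\C\oplus\fs\oplus\fs^{\otimes2}$. If $j_0\geq8$, the preimage of $F_0$ in the classical group contradicts proposition \ref{gt}.

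Finitely many $\fs$ remain, and it suffices to exclude each of them for large $j_0$. Otherwise, a compact form of $\Int(\fs)$ would have finite subgroups as above for arbitrarily large $j_0$. By the Peter-Weyl theorem, their uniform measures would converge to Haar measure. By Jordan's theorem, they have abelian subgroups of bounded index. So the closed set of commuting pairs would have positive Haar measure, which is false.
\end{proof}

\begin{proof}[Proof of theorem \ref{A}]
Let $V=V_g(\cC)$, and let $H\subset GL(V)$ be the group fixing the forms in the statement. By proposition \ref{span}, for large $g$ these span all $\Gamma_g$-invariant forms on $(\End V)^{\otimes n}$, $n\leq n_0$. Since $\Gamma_g$ acts unitarily, this span is stable under the conjugation induced by Hermitian adjoints. So $H$ is closed under adjoints, hence reductive. Lemma \ref{group} applies to $G_g(\cC)\subset H$. It gives $[\fh,\fh]\subset\fg\subset\fh$, and so $[\fg,\fg]=[\fh,\fh]$.
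\end{proof}

Theorem \ref{B} rests on the following gap in the possible dimensions.

\begin{proposition}\label{gap}
For every $\cC$ there is $c>1$ such that, for large $g$, every non-trivial irreducible $\fm_g(\cC)$-submodule of $V_g(\cC)$ has dimension at least $c^g$.
\end{proposition}

\begin{proof}
Let $U$ be an irreducible constituent of $V_g(\cC)$ on which $\fm_g(\cC)$ acts non-trivially. Its irreducible $\fm_g(\cC)$-submodules are conjugate under $\Gamma_g$ up to isomorphism. It is therefore enough to find one of large dimension.

Identify $U$ with a new constituent of $V_g(\cD)$, where $\cD=\cC_A$. There are finitely many possible $\cD$, so we may fix one. The algebras $\fm_g(\cC)$ and $\fm_g(\cD)$ have the same image in $\End U$, since this image depends only on the representation $U$.

Let $h$ be the least genus with $\fm_h(\cD)\neq0$. The mapping class group of a surface of genus $h$ with one boundary circle acts projectively on $\bigoplus_X V_h(X)$. Let $\fk$ be the derived Lie algebra of its Zariski closure. It is semisimple, and non-zero because it maps onto $\fm_h(\cD)$. Let $e$ be the projection onto the sum of the non-trivial $\fk$-isotypic components.

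Use this $e$ in lemma \ref{bin}. The $m$ disjoint subsurfaces give a homomorphism $\fk^{\oplus m}\to\fm_g(\cD)$. An irreducible $\fk^{\oplus m}$-submodule of $V_g(\cD)$ lies in $V_J$, where $J$ is the set of summands acting non-trivially on it. It has dimension at least $2^{|J|}$.

By lemma \ref{bin} and the weak law of large numbers,
$$\sum_{|J|\leq\tau m/2}\dim V_J=o(\dim V_g(\cD)).$$
By (\ref{dimN}), these $V_J$ cannot together contain $U$ when $g$ is large. So $U$ contains an irreducible $\fk^{\oplus m}$-module of dimension at least $2^{\tau m/2}$. This module also occurs in one of the irreducible $\fm_g(\cC)$-summands of $U$. Since $m=\lfloor(g-1)/h\rfloor$, the result follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
A simple ideal of $\fm_g(\cC)$ is a non-trivial irreducible submodule of $\End V_g(\cC)=V_g(\cC\boxtimes\bar\cC)$. Moreover, $\fm_g(\cC\boxtimes\bar\cC)$ is $\fm_g(\cC)$ acting by commutators. By proposition \ref{gap} for $\cC\boxtimes\bar\cC$, the ideal has exponentially large dimension. This proves (i).

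By (i) and (\ref{ver2}), there is a constant $b'$ with $\dim V_g(\cC)\leq(\dim W)^{b'}$ for every natural module $W$. A non-trivial module of one of the simple ideals has dimension at least $\dim W$. Hence at most $b'$ ideals act non-trivially on a given irreducible submodule of $V_g(\cC)$. Finally, let $\dim W$ be large compared with $b'$. By Weyl's dimension formula, an irreducible module of dimension at most $(\dim W)^{b'}$ then occurs in a tensor product of boundedly many copies of $W$ and $W^*$. This proves (ii).
\end{proof}

\section{Simple categories and density.}\label{simp}

\begin{lemma}\label{match}
Let $\cD_1,\dots,\cD_s$ be simple and not pointed. Let $A$ be an \'etale algebra in $\cD_1\boxtimes\dots\boxtimes\cD_s$ with $A\cap\cD_i=\one$ for all $i$. Then $A$ is a product, over some disjoint pairs $\{i,j\}$, of algebras $L_\phi$ attached to braided equivalences $\phi\colon\cD_i\to\bar\cD_j$.
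\end{lemma}

\begin{proof}
We first show that every non-trivial fusion subcategory of such a product contains a factor. It contains a simple object $X=X_1\boxtimes\dots\boxtimes X_s$ with some $X_j\neq\one$. The invertible objects of $\cD_j$ span a proper fusion subcategory, so $X_j$ is not invertible. Hence $X\otimes X^*$ contains a non-trivial simple object of $\cD_j$, and this object generates $\cD_j$.

Now apply proposition \ref{dno} to $\cD_1\boxtimes\cE$, where $\cE=\cD_2\boxtimes\dots\boxtimes\cD_s$. By induction on $s$, the algebra $A_2=A\cap\cE$ has the required form. So $\cE_{A_2}$ is the product of the unpaired factors. If $\cB_1=\Vect$, then $A=A_2$. Otherwise $\cB_1=\cD_1$, and $\cB_2$ is simple. By the first paragraph, $\cB_2$ is then an unpaired factor $\cD_j$, and $A$ is the product of $A_2$ with an algebra $L_\phi$ for the pair $\{1,j\}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{C}]
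Put $N=V_g^\new(\cD)$, so that $N^*=V_g^\new(\bar\cD)$. In case (i), let $H$ be the centralizer of $Q$ in $GL(N)$. Thus $H=\prod GL(N_\chi)$.

In case (ii), choose a braided equivalence $\psi\colon\cD\to\bar\cD$. Let $H$ be the subgroup of that centralizer which also preserves the form $\langle x,V_g(\psi)y\rangle$. This form is invariant and non-degenerate, and the $N_\chi$ are irreducible and pairwise non-isomorphic. Hence $H$ has one factor $GL(N_\chi)$ for each pair of distinct dual constituents, and one factor $O(N_\chi)$ or $Sp(N_\chi)$ for each self-dual one.

In both cases $H$ contains the monodromy group $G$ of $N$. By proposition \ref{span}, for large $g$ and $n\leq n_0$, the $G$-invariant forms on $(N\otimes N^*)^{\otimes n}$ are spanned by restrictions of forms $\omega_L$. By lemma \ref{kill}, we may assume that $L$ meets each of the $2n$ factors trivially. Then lemma \ref{match} applies, and every factor is paired since $L$ is Lagrangian. So $\omega_L$ is a product of bilinear forms (\ref{graph}), each of which is $H$-invariant.

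Lemma \ref{group} now gives $[\fh,\fh]\subset\fg\subset\fh$. Since $\Gamma_g$ has finite abelianization, each character $\det N_\chi$ has finite order. Hence $\fg=[\fh,\fh]$.
\end{proof}

\begin{proof}[Proof of theorem \ref{D}]
One direction is theorem \ref{C}. Conversely, assume that $U$ has full classical monodromy. Since $\dim U>1$, we have $\cD\neq\Vect$, and $\dim U$ is exponentially large by (\ref{dimN}). Put $V=V_g(\cD)$.

Suppose that $\cD$ is pointed. Then $\End V$ is spanned by the operators of colored links in the thickened surface. These span finitely many lines, which $\Gamma_g$ permutes. So $\fm_g(\cD)$ acts trivially on $\End V$, a contradiction.

Suppose now that $\cD$ has a fusion subcategory $\cB\neq\Vect,\cD$. Let $S_\cB\subset\End V$ be spanned by the $\cB$-colored graphs in the thickened surface. Such a graph can be pushed into a neighborhood of a bouquet of $2g$ circles and fused to a single coupon. Hence $\dim S_\cB\leq(\dim\cB)^{2g}$. Put
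$$S=\sum_{\phi\in Q}S_{\phi(\cB)}.$$
This is a $\Gamma_g$-submodule of $\End V$. By (\ref{ver1}) and (\ref{dimN}), $\dim S=o((\dim U)^2)$.

Compressing by an equivariant projection $V\to U$ maps $S$ onto a submodule of $\End U$. For a full classical group of large rank, any submodule containing a non-scalar operator has dimension at least $\binom{\dim U}2-1$. So every element of $S$ compresses to a scalar. We now find one which does not.

Let $\gamma$ be the meridian of section \ref{newsec}, and let $W_Y(\gamma)$ be its curve operator of color $Y$. The operator
$$\frac1{\dim\cB}\sum_{Y\in I(\cB)}d_YW_Y(\gamma)$$
projects onto the colors of $\gamma$ which centralize $\cB$ \cite{Mu}. Let $P\in S$ be the sum of these projections for the subcategories $\phi(\cB)$, $\phi\in Q$. It has eigenvalue $|Q|$ on the trivial color. Since $\cD$ is modular, it has a smaller eigenvalue on some other color.

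Each eigenspace of $P$ has the form $V_g[T]$, and has dimension at least $\dim V_{g-1}$ by (\ref{V}). We may take $U=\varepsilon V_g^\new$, where $\varepsilon$ is a primitive idempotent of $\C[Q]$. By lemma \ref{trace}, $\dim\varepsilon V_g[T]$ is at least a fixed fraction of $\dim V$. By proposition \ref{newp}, $U$ has codimension $o(\dim V)$ in $\varepsilon V$. Hence $U$ meets every eigenspace of $P$ non-trivially, and the compression of $P$ is not a scalar. This contradiction shows that $\cD$ is simple.
\end{proof}

\begin{proof}[Proof of corollary \ref{E}]
Density means that $\fm_g(\cC)=\mathfrak{sl}(V_g(\cC))$. Under (iii), every constituent is new and $Q=1$, so theorem \ref{C}(i) gives (i). Clearly (i) implies (ii).

Assume (ii), and take a large $g$ with dense image. An \'etale algebra $A\neq\one$ would give a non-zero equivariant map $V_g(F_A)$ to a space of smaller dimension, contradicting irreducibility. So there is none, and $V_g(\cC)$ is new. By proposition \ref{newp}, irreducibility forces $\Aut(\cC)=1$. By theorem \ref{D}, $\cC$ is simple and not pointed. Finally, an equivalence $\cC\simeq\bar\cC$ would give an invariant bilinear form on $V_g(\cC)$, which is impossible as $\dim V_g(\cC)>2$.
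\end{proof}

\begin{thebibliography}{BHMV}

\bibitem[AF]{AF} J.E. Andersen, J. Fjelstad, {\em Reducibility of quantum representations of mapping class groups}, Lett. Math. Phys. 91 (2010).

\bibitem[AM]{AM} J.E. Andersen, G. Masbaum, {\em Involutions on moduli spaces and refinements of the Verlinde formula}, Math. Ann. 314 (1999).

\bibitem[AU]{AU} J.E. Andersen, K. Ueno, {\em Construction of the Witten-Reshetikhin-Turaev TQFT from conformal field theory}, Invent. Math. 201 (2015).

\bibitem[BK]{BK} B. Bakalov, A. Kirillov Jr., {\em Lectures on tensor categories and modular functors}, Amer. Math. Soc., 2001.

\bibitem[Ba]{Ba} A. Barbar, {\em Automorphism-weighted ensembles from TQFT gravity}, preprint, 2025.

\bibitem[BHMV]{BHMV} C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, {\em Topological quantum field theories derived from the Kauffman bracket}, Topology 34 (1995).

\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych, V. Ostrik, {\em The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013).

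\bibitem[DNO]{DNO} A. Davydov, D. Nikshych, V. Ostrik, {\em On the structure of the Witt group of braided fusion categories}, Selecta Math. 19 (2013).

\bibitem[DT]{DT} N. Dunfield, W. Thurston, {\em Finite covers of random 3-manifolds}, Invent. Math. 166 (2006).

\bibitem[DS]{DS} A. Dymarsky, A. Shapere, {\em TQFT gravity and ensemble holography}, J. High Energy Phys. (2025).

\bibitem[ENO]{ENO} P. Etingof, D. Nikshych, V. Ostrik, {\em On fusion categories}, Ann. of Math. 162 (2005).

\bibitem[FLW]{FLW} M. Freedman, M. Larsen, Z. Wang, {\em The two-eigenvalue problem and density of Jones representation of braid groups}, Comm. Math. Phys. 228 (2002).

\bibitem[FS]{FS} J. Fuchs, C. Schweigert, {\em Consistent systems of correlators in non-semisimple conformal field theory}, Adv. Math. 307 (2017).

\bibitem[GYZ]{GYZ} L. Giorgetti, W. Yuan, X. Zhao, {\em Separable algebras in multitensor C*-categories are unitarizable}, AIMS Math. 9 (2024).

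\bibitem[GT]{GT} R. Guralnick, P.H. Tiep, {\em Decompositions of small tensor powers and Larsen's conjecture}, Represent. Theory 9 (2005).

\bibitem[Ka]{Ka} N. Katz, {\em Larsen's alternative, moments, and the monodromy of Lefschetz pencils}, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem[KO]{KO} A. Kirillov Jr., V. Ostrik, {\em On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{sl}_2$ conformal field theories}, Adv. Math. 171 (2002).

\bibitem[KR]{KR} L. Kong, I. Runkel, {\em Cardy algebras and sewing constraints, I}, Comm. Math. Phys. 292 (2009).

\bibitem[LW]{LW} M. Larsen, Z. Wang, {\em Density of the $SO(3)$ TQFT representation of mapping class groups}, Comm. Math. Phys. 260 (2005).

\bibitem[La]{La} Y. Laszlo, {\em Hitchin's and WZW connections are the same}, J. Differential Geom. 49 (1998).

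\bibitem[Mu]{Mu} M. M\"uger, {\em On the structure of modular categories}, Proc. London Math. Soc. 87 (2003).

\bibitem[NRS]{NRS} G. Nebe, E. Rains, N. Sloane, {\em Self-dual codes and invariant theory}, Springer, 2006.

\bibitem[Pr]{Pr} C. Procesi, {\em Lie groups. An approach through invariants and representations}, Springer, 2007.

\bibitem[Ro]{Ro} J. Roberts, {\em Irreducibility of some quantum representations of mapping class groups}, J. Knot Theory Ramifications 10 (2001).

\bibitem[RR]{RR} I. Romaidis, I. Runkel, {\em Mapping class group representations and Morita classes of algebras}, Quantum Topol. 14 (2023).

\bibitem[Sa]{Sa} S. Sawin, {\em Closed subsets of the Weyl alcove and TQFTs}, Pacific J. Math. 228 (2006).

\bibitem[Tu]{Tu} V. Turaev, {\em Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.

\end{thebibliography}

\end{document}
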